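\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Qv}{Q_{\mathrm{vmv}}}
\newcommand{\Ql}{Q_{\mathrm{lin}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tT}{\widetilde{\Theta}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}

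\title{Testing Every Stable Spectral Property Using Linear Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many linear measurements are needed to test an arbitrary property of the eigenvalues of a symmetric $d\times d$ matrix $A$, provided that the property tolerates moving each eigenvalue $\lambda$ by $\eps(|\lambda|+\|A\|_F/\sqrt d)$. Up to a factor $\mathrm{poly}(\log d,1/\eps)$, the answer is an explicit quantity, and it is attained by a single tester whose queries depend on the property only through their number. Roughly, $K$ adaptive measurements reveal approximate multiplicities of the eigenvalues larger than $\|A\|_F/K^{1/2}$, approximate low-order moments of the other eigenvalues, and nothing else. For non-adaptive measurements the threshold is $\|A\|_F/K^{1/4}$.

Our lower bounds hold for arbitrary linear measurements with exact real answers, while our tester makes only vector-matrix-vector queries. For all such properties it follows that these two models are equally powerful, that the Gaussian sketch $G^TAG$ is nearly optimal among all linear sketches, and that adaptivity gives at most a quadratic saving. As applications, we obtain nearly tight bounds for counting negative eigenvalues, and for testing constant Schatten-$p$ distance from the positive semidefinite cone, a problem posed by Needell, Swartworth and Woodruff.
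\end{abstract}

\section{Introduction}

Many questions about a real symmetric matrix $A\in\R^{d\times d}$ depend only on its eigenvalues. One may ask whether $A$ is positive semidefinite (PSD), how many directions of steep negative curvature it has, or how large its Schatten norms are. We ask how much access to $A$ such questions require.

We consider two query models. A \emph{linear measurement} returns $\inner{M}{A}=\Tr(M^TA)$ for a matrix $M$ of our choice. A \emph{vector-matrix-vector query} \cite{RWZ20} is the rank-one case $u^TAv$. The first model captures linear sketching, with any number of rounds. The second is often all that is available, for instance when $A$ is the Hessian of a function that we can only evaluate. In both models the answers are exact, and only queries are counted.

Needell, Swartworth and Woodruff \cite{NSW22} found the complexity of PSD testing with vector-matrix-vector queries. Three patterns recur in their two-sided bounds. General measurements do no better than rank-one queries, a Gaussian bilinear sketch is optimal among non-adaptive testers, and adaptivity gives at most a quadratic saving. (For adaptive general measurements their lower bound assumes bounded bit complexity.) We show that all three patterns hold for every spectral problem that tolerates small perturbations, and we compute the query complexity of every such problem.

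\begin{definition}\label{def:problem}
A \emph{spectrum} is a multiset $\lambda$ of $d$ real numbers, not all zero. An \emph{$\eps$-perturbation} of $\lambda$ is a spectrum $\lambda'$ that satisfies, in some ordering,
\[
|\lambda_i'-\lambda_i|\le \eps\big(|\lambda_i|+\|\lambda\|_2/\sqrt d\big)\qquad\text{for all } i.
\]
A \emph{spectral problem} $\cP=(\cY,\cN)$ is a pair of sets of spectra. A tester for $\cP$ outputs True with probability at least $2/3$ if the spectrum of $A$ is in $\cY$, and False with probability at least $2/3$ if it is in $\cN$. The problem $\cP_\eps$ is obtained by adding to each set all $\eps$-perturbations of its members. We write $\Ql(\cP)$ and $\Qv(\cP)$ for the least positive number of queries that suffices in the two models, or $\infty$ if there is no tester.
\end{definition}

Our theorems hold for every $\cP$ and compare $\cP$ with $\cP_\eps$. We informally call a problem \emph{stable} when the two have about the same complexity. An $\eps$-perturbation has $\ell_p$ size at most $2\eps\|\lambda\|_p$ for every $p\ge2$. So for tolerant testing of any spectral property in relative Schatten-$p$ distance, $p\ge 2$, passing to $\cP_\eps$ only moves the two distance parameters by $O(\eps)$. The notion is much finer than this, however. With $\eps$ constant, one can still ask for the exact number of eigenvalues in an isolated cluster near $\gamma\|A\|_F$, for any $\gamma\ge d^{-1/2}$.

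\subsection{Our Contributions}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|p{6.1cm}||l|l|l|}
\hline
\textbf{Problem} & \textbf{Adaptive} & \textbf{Non-adaptive} & \\
\hline
Any stable spectral problem & $\kappa$ with $\rho=K^{-1/2}$ & $\kappa$ with $\rho=K^{-1/4}$ & Theorem~\ref{thm:main}\\
$r$ versus $r+\Delta$ negative eigenvalues at scale $\gamma\|A\|_F$ & $\tT(\gamma^{-2}(1+r/\Delta^2))$ & $\tT(\gamma^{-4})$ & Corollary~\ref{cor:count}\\
PSD versus constant Schatten-$p$ distance, $1\le p<\infty$ & $\tT(d)$ & $\tT(d^2)$ & Corollary~\ref{cor:psd}\\
\hline
\end{tabular}
\caption{Summary of results. Each upper bound uses vector-matrix-vector queries, and each lower bound holds for exact general linear measurements.}
\end{table}

We treat the \emph{adaptive setting} and the \emph{non-adaptive setting} together. They differ in one parameter of the following definition.

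\begin{definition}\label{def:twins}
Let $K\ge1$. Set $\rho=K^{-1/2}$ in the adaptive setting and $\rho=K^{-1/4}$ in the non-adaptive setting. If $\rho\ge4/\sqrt d$, call a number $x$ \emph{light} when $|x|\le\rho$ and \emph{heavy} otherwise. If $\rho<4/\sqrt d$, call every number heavy. Put $w(x)=|x|+1/\sqrt d$.

Two spectra $\lambda,\lambda'$ are \emph{$K$-twins} if, after a common positive rescaling, both have Euclidean norm in $[1/2,1]$ and
\begin{align}
\sum_{x\ \mathrm{heavy}} w(x)^2\big(\sqrt{n_x}-\sqrt{n'_x}\big)^2&\le \frac1K,\label{eq:H}\\
\Big|\sum_{\lambda_i\ \mathrm{light}}\lambda_i^p-\sum_{\lambda_i'\ \mathrm{light}}(\lambda_i')^p\Big|&\le \frac{2^p\rho^{p-2}}{\sqrt K}\qquad\text{for all integers } p\ge1.\label{eq:L}
\end{align}
Here $n_x$ and $n_x'$ are the multiplicities of $x$ in $\lambda$ and $\lambda'$. Let $\kappa(\cP)$ be the supremum of all $K$ for which some $\lambda\in\cY$ and $\lambda'\in\cN$ are $K$-twins, or $1$ if there is no such $K$.
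\end{definition}

As a mnemonic, imagine drawing $K$ eigenvalues with probabilities proportional to their squares, and observing each with additive noise $\rho$. Condition \eqref{eq:H} is a Hellinger bound on the eigenvalues that can be resolved, and \eqref{eq:L} is a moment bound on those that cannot.

\paragraph{A Characterization of Query Complexity.} Our main result is that twins are the only obstruction to testing.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge2$, $0<\eps\le1/100$ and $L=(C\eps^{-1}\log d)^C$. In both settings, every spectral problem $\cP$ satisfies
\[
\Qv(\cP)\le L\,\kappa(\cP_\eps)\qquad\text{and}\qquad \kappa(\cP)\le L\,\Ql(\cP_\eps).
\]
\end{thm}

\paragraph{Rank-One Queries Suffice.} Two successive $\eps/3$-perturbations form an $\eps$-perturbation. Hence, after increasing $C$,
\[
\Ql(\cP)\le\Qv(\cP)\le L\,\Ql(\cP_\eps)
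\]
in both settings. Some stability is necessary here: the factor $L$ cannot be replaced by $o(1/\eps)$ (Remark~\ref{rmk:necessary}).

\paragraph{A Universal Sketch.} Our non-adaptive tester reads only $G^TAG$ for a Gaussian matrix $G$. So if any linear sketch of dimension $k$ solves $\cP_\eps$, then a Gaussian sketch with $\sqrt{Lk}$ columns solves $\cP$.

\paragraph{The Power of Adaptivity.} Non-adaptive $K^2$-twins are adaptive $K$-twins. So if $k$ adaptive linear measurements solve $\cP_\eps$, then a Gaussian sketch with $Lk$ columns solves $\cP$. This quadratic gap is attained by PSD testing \cite{NSW22}. Moreover, our adaptive tester needs only $L\sqrt k$ rounds to make its $Lk$ queries.

\paragraph{Applications.} Theorem~\ref{thm:main} reduces questions about query complexity to questions about lists of numbers. In Section~\ref{sec:apps} we use it to find the cost of counting negative eigenvalues. We also answer, for constant distance, the question of \cite{NSW22} on testing when distance is measured by the $\ell_p$ norm of all the negative eigenvalues.

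\subsection{Our Techniques}

\paragraph{The Tester.} We run a Chebyshev recurrence of degree $r$, and replace each matrix-vector product by an unbiased estimate built from about $r$ vector-matrix-vector queries. The resulting noise is proportional to $\|Av\|$, where $v$ is the input vector. Repeated band-pass filtering therefore suppresses its own noise. This lets us count the eigenvalues in a window with variance proportional to the number of \emph{nearby} eigenvalues, which is what a Hellinger bound requires. Chebyshev recurrences with noisy products appear in \cite{APJ18,BKM22}, and the estimator $gg^TA$ is the one used in the Oja iteration of \cite{NSW22}.

\paragraph{Hiding a Heavy Eigenvalue.} The main difficulty is to show that an adaptive algorithm cannot tell multiplicity $n$ from $n+1$, although it may well find vectors in the eigenspace. We show that the likelihood of a transcript is nearly log-convex in $n$. Since likelihoods integrate to one, this forces neighboring transcript distributions to be close. Log-convexity is checked one transcript at a time. We may therefore choose which directions to condition on after seeing all the measurements.

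\paragraph{Hiding the Light Eigenvalues.} We turn one list of light eigenvalues into the other by moves that each change $O(\log d)$ entries. Most moves preserve the first $O(\log d)$ power sums, and a Taylor expansion shows that they are invisible. The others are controlled by an adaptive substitute for the $\chi^2$ method of \cite{IS03}. Random rotation, Gaussian smoothing, a moment-preserving path and the Steinitz lemma were used by Yang \cite{Yan26} for non-adaptive sketches of Schatten norms. Our argument applies to arbitrary spectra, to approximately matching moments, and to adaptive algorithms.

\subsection{Additional Related Work}

\paragraph{Individual Spectral Problems.} Non-adaptive sketches are well understood for eigenvalue estimation \cite{AN13,SW23}, and for the operator norm and even Schatten norms \cite{LNW14,LW16}. The remaining Schatten norms were settled up to polylogarithmic factors in \cite{Yan26}. Swartworth and Woodruff \cite{SW23} compare Wishart matrices of ranks $r$ and $r+2$ under matrix-vector queries, which is the closest precursor of our Lemma~\ref{lem:mult}. Kacham and Woodruff \cite{KW23} bound the number of rounds of general measurements needed for matrix recovery.

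\paragraph{Canonical Testers.} Theorem~\ref{thm:main} is modeled on the canonical testers of Goldreich and Trevisan \cite{GT03} for graphs, and of Valiant \cite{Val11} for symmetric properties of distributions. The latter also assumes continuity, and treats frequent elements separately from the moments of rare ones. For matrices, adaptive matrix-vector algorithms can be reduced to block Krylov algorithms \cite{CDL23}, and a quadratic bound on the benefit of adaptivity is known for vector-matrix-vector queries \cite{NSW22}. Those simulations rely on each query involving only a few vectors, and do not apply to general measurements.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm. For a polynomial, $\|f\|_\infty$ is the maximum of $|f|$ on $[-2,2]$. The symbols $\tT$ and $\widetilde O$ hide powers of $\log d$.

The letters $c$ and $C$ denote positive absolute constants. From now on $L$ denotes a quantity bounded by $(C\eps^{-1}\log d)^C$. All three may change from line to line. We fix $P=\lceil C\log d\rceil$ with $C$ large, so that $2^{-P}\le d^{-10}$. Note that $\rho^2\sqrt K\le1$ in both settings.

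If $K>4d^2$, then \eqref{eq:H} forces $K$-twins to be equal, and $K$ queries suffice to read $A$. Theorems~\ref{thm:upper} and~\ref{thm:lower} below are then trivial. They are therefore also trivial when $d\le L$. So we assume that $K\le4d^2$, and that $d$ exceeds any particular quantity $L$ that we need. Condition \eqref{eq:L} is then automatic for $p>P$, since its left side is at most $2\rho^{p-2}$.

Finally, we fix a grid. Put $\delta=\eps/\log^2d$ and
\[
t_j=\operatorname{sign}(j)\,\big((1+\delta)^{|j|}-1\big)/\sqrt d,\qquad\text{so that}\quad w(t_j)=(1+\delta)^{|j|}/\sqrt d .
\]
\emph{Cell $j$} is the interval $[t_j,t_{j+1}]$. Let $J\le L$ be least with $t_J\ge1$. Only the cells $-J\le j<J$ will contain eigenvalues.

\section{Vector-matrix-vector queries}

\begin{thm}\label{thm:upper}
In both settings and for each $K\ge1$, there is an algorithm that makes $LK$ vector-matrix-vector queries and outputs a set $\cC$ of spectra such that
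\begin{enumerate}
\item[(i)] $\cC$ contains the spectrum of $A$ with probability at least $9/10$;
\item[(ii)] any two members of $\cC$ have $\eps$-perturbations that are $K$-twins.
\end{enumerate}
The adaptive algorithm uses $L\sqrt K$ rounds. The non-adaptive algorithm reads only $G^TAG$, where $G$ is Gaussian with $L\sqrt K$ columns.
\end{thm}

The first inequality of Theorem~\ref{thm:main} follows: take $K=2\kappa(\cP_\eps)$, and output True exactly when $\cC$ meets $\cY$.

\subsection{Two trace estimators}

In this subsection $\|A\|_F\le1$, and all polynomials have degree at most $r$, where $2\le r\le d^C$.

\begin{lem}\label{lem:poly}
For every polynomial $f$ and $0<\alpha\le1$ there is a random matrix $T$ with $\E T=f(A)$ such that
\begin{enumerate}
\item[(a)] $\cov(Tv)\preceq\alpha\|f\|_\infty^2\|Av\|^2I$ for every vector $v$;
\item[(b)] $\var\Tr(AT)\le\alpha\|xf(x)\|_\infty^2$.
\end{enumerate}
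The vector $Tv$ can be computed with $O(\alpha^{-1}r^2\log^2r)$ queries in $r$ rounds.
\end{lem}

\begin{proof}
Define polynomials $u_t$ by $u_t(2\cos\theta)=\sin((t+1)\theta)/\sin\theta$. They satisfy $u_{t+1}=xu_t-u_{t-1}$, and $u_t^2\le4/3$ on $[-1,1]$. Write $f=\sum_{t\le r}a_tu_t$. Let $b=\lceil C\alpha^{-1}r\log^2r\rceil$, and let $\Sigma_s$ be the average of $gg^T$ over $b$ fresh standard Gaussian vectors $g$. Set
\[
X_{-1}=0,\qquad X_0=I,\qquad X_{s+1}=\Sigma_sAX_s-X_{s-1},\qquad T=\sum_ta_tX_t .
\]
Each step of this recurrence, applied to $v$, costs $b$ queries. The errors $E_s=(\Sigma_s-I)AX_s$ are martingale differences, and
\[
X_t=u_t(A)+\sum_{s<t}u_{t-s-1}(A)E_s,\qquad T=f(A)+\sum_{s<r}W_s(A)E_s,\qquad W_s=\sum_{t>s}a_tu_{t-s-1}.
\]
The conditional covariance of $E_sv$ is at most $(2/b)\|AX_sv\|^2I$. Since $b\ge8r$, induction gives
\begin{equation}\label{eq:energy}
\E\|AX_tv\|^2\le\frac43\|Av\|^2+\frac8{3b}\sum_{s<t}\E\|AX_sv\|^2\le2\|Av\|^2 .
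\end{equation}
Next, $|W_s(2\cos\theta)\sin\theta|\le|\sum_{t>s}a_te^{\ii(t+1)\theta}|$. Up to a factor $2\ii$, this sum is a consecutive block of the Fourier series of $f(2\cos\theta)\sin\theta$. The Dirichlet kernel has $L^1$ norm $O(\log r)$, so $|W_s|\le C\|f\|_\infty\log r$ on $[-1,1]$. With \eqref{eq:energy} this proves (a).

Let $\widetilde W_s$ be defined like $W_s$, with $xf=\sum_t(a_{t-1}+a_{t+1})u_t$ in place of $f$. The recurrence for $u_t$ gives $\widetilde W_s=xW_s+a_s$. Hence $xW_s=\widetilde W_s-\widetilde W_s(0)$ is bounded by $C\|xf\|_\infty\log r$ on $[-1,1]$. Applying \eqref{eq:energy} to the columns of $AW_s(A)$, we get
\[
\var\Tr(AW_s(A)E_s)\le\frac2b\,\E\|AX_sAW_s(A)\|_F^2\le\frac4b\,\|AW_s(A)\|^2 .
\]
Summing over $s$ proves (b).
\end{proof}

The adaptive estimator first applies a filter $\psi$ repeatedly.

\begin{lem}\label{lem:adaptive}
Let $\|f\|_\infty,\|\psi\|_\infty\le1$. With $Lr^2$ queries in $Lr$ rounds one can compute an unbiased estimate of $\Tr(Af(A)\psi(A)^P)$ whose variance is at most $C(\|Af(A)\|_F^2+\|A\psi(A)\|_F^2+4^{-P})$.
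\end{lem}

\begin{proof}
Use Lemma~\ref{lem:poly} with $\alpha=1/(4P)$ to draw independent matrices $T_1,\dots,T_P$ for $\psi$ and $T_{P+1}$ for $f$. Let $v_0$ be standard Gaussian, let $v_s=T_sv_{s-1}$, and output $Y=v_0^TAv_{P+1}$. Below we abbreviate $f(A)$ and $\psi(A)$ by $f$ and $\psi$.

Condition on $v_0$, and put $a=\|Av_0\|^2$ and $e_s=\E\|Av_s\|^2$. For $s\le P$ we have $v_s=\psi^sv_0+\sum_{u\le s}\psi^{s-u}\xi_u$, where the $\xi_u$ are martingale differences with $\cov\xi_u\preceq\alpha e_{u-1}I$. Thus
\[
e_s\le\|A\psi^sv_0\|^2+\alpha\sum_{u=1}^s\|A\psi^{s-u}\|_F^2\,e_{u-1}.
\]
By induction $e_s\le2a$. Using this bound for the terms with $u<s$ gives $e_s\le\|A\psi v_0\|^2+a\|A\psi\|_F^2+e_{s-1}/4$, and so
\[
e_P\le2\|A\psi v_0\|^2+2a\|A\psi\|_F^2+4^{-P}a .
\]
The first $P$ stages contribute at most $2P\alpha a\|Afv_0\|^2$ to $\var(Y\mid v_0)$, and the last contributes at most $\alpha ae_P$. Now average over $v_0$, using $\E[a\|Mv_0\|^2]\le3\|M\|_F^2$. Finally, $\E[Y\mid v_0]=v_0^TAf\psi^Pv_0$ has the required mean, and variance at most $2\|Af\|_F^2$.
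\end{proof}

The non-adaptive estimator applies the same $T$ to many vectors.

\begin{lem}\label{lem:sketch}
Let $\|f\|_\infty\le1$. From a Gaussian sketch $G^TAG$ with $Lr^2$ columns one can compute an unbiased estimate of $\Tr(Af(A))$ whose variance is at most $C(\|xf\|_\infty^2+r^{-2})$.
\end{lem}

\begin{proof}
Take $T$ from Lemma~\ref{lem:poly} with $\alpha=1$, and average $v^TATv$ over $r^2$ independent standard Gaussian vectors $v$. Let $G$ collect these vectors and those defining $T$. The average is then a polynomial in the entries of $G^TAG$. Its variance is at most $\var\Tr(AT)+2r^{-2}\E\|AT\|_F^2$. Part (b) bounds the first term, and part (a) gives $\E\|AT\|_F^2\le2$.
\end{proof}

\subsection{A universal tester}

Averaging $O(1)$ values $(g^TAg')^2$, with $g,g'$ independent Gaussians, estimates $\|A\|_F$ to within one percent with probability $0.99$. We rescale and assume that $\|A\|_F\in[0.7,0.8]$. The rescaling does not affect the choice of $G$.

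The \emph{zone} of $t_j$ is the interval of radius $\delta w(t_j)/4$ around $t_j$. The zones are disjoint. Put $\eta=\exp(-\log^3d)$. There is a polynomial of degree $L/w(t_j)$ that maps $[-5,5]$ into $[0,1]$, and is within $\eta$ of $0$ to the left of this zone and of $1$ to its right. This is the standard approximation of the sign function, which has degree $O(h^{-1}\log(1/\eta))$ for transition width $h$ \cite{GSLW19}. Let $s_j$ equal this polynomial in the zone, $0$ to the left of the zone, and $1$ to its right. For a spectrum $\lambda$ define the soft counts
\[
F_j=\sum_is_j(\lambda_i),\qquad m_j=F_j-F_{j+1}\ge0,\qquad \bar m_j=1+\sum_{|i-j|\le2}m_i .
\]
If $\rho\ge4/\sqrt d$, let $j_0\ge1$ be the largest index with $t_{j_0}\le\delta\rho$. The cells $-j_0\le j<j_0$ form the \emph{core}. The function $\chi=s_{-j_0}-s_{j_0}$ is supported in $[-2\delta\rho,2\delta\rho]$, and we put $\mu_p=\sum_i\chi(\lambda_i)\lambda_i^p$. If $\rho<4/\sqrt d$, there is no core and $\mu_p=0$. In either case, every cell $j$ outside the core has $w(t_j)\ge c\delta\rho$.

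Let $\zeta=c\delta^2/J^4$ for a sufficiently small constant $c$.

\begin{lem}\label{lem:summary}
With the resources stated in Theorem~\ref{thm:upper}, one can compute numbers $\hat m_j$ and $\hat\mu_p$ such that with probability $0.99$,
\begin{equation}\label{eq:summary}
|\hat m_j-m_j|\le\zeta+\frac{\zeta\sqrt{\bar m_j}}{w(t_j)\sqrt K},\qquad |\hat\mu_p-\mu_p|\le\frac{\zeta\rho^{p-2}}{\sqrt K}
\end{equation}
for all cells $j$ outside the core and all $1\le p\le P$.
\end{lem}

\begin{proof}
Fix $j$ and write $w=w(t_j)$. Let $a=-1/\sqrt d$ if $j\ge0$, and $a=1/\sqrt d$ otherwise. We apply the estimators to $B=(A-aI)/2$, which has $\|B\|_F\le1$. Let $\phi$ be the polynomial approximating $s_j-s_{j+1}$, and put
\[
f(y)=w\,\frac{\phi(2y+a)-\phi(a)}{y}.
\]
For $|y|\le w/4$ we have $|\phi(2y+a)|\le2\eta$, so $|f|\le1$ there by the Markov brothers' inequality. For $w/4\le|y|\le2$ we have $|f|\le5$. Also $\|yf\|_\infty\le2w$ and $\Tr(Bf(B))=w(m_j\pm4d\eta)$. The degree is at most $r=L/w$.

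In the non-adaptive setting, Lemma~\ref{lem:sketch} estimates $m_j$ with variance $O(1)$ using $L/w^2\le L\sqrt K$ columns. We average $C/\zeta^2$ copies.

In the adaptive setting, let $\psi(y)$ be the polynomial approximating $(s_{j-1}-s_{j+2})(2y+a)$. The function $s_{j-1}-s_{j+2}$ equals $1$ on the support of $s_j-s_{j+1}$, and its own support contains at most $\bar m_j$ eigenvalues. So Lemma~\ref{lem:adaptive} estimates $m_j$ with bias $O(Pd\eta)$ and variance $O(\bar m_j)$, using $L/w^2$ queries. We average $\lceil CKw^2/\zeta^2\rceil$ copies, at a total cost of $L(K+w^{-2})\le LK$.

For $\mu_p$ we work with $A$ itself. Take $f(x)=(x/\rho)^{p-1}\phi(x)$, where $\phi$ now approximates $\chi$. Then $\|f\|_\infty\le2$, $\|xf\|_\infty\le C\rho$ and $r=L/\rho$. Moreover $\rho^{p-1}\Tr(Af(A))=\mu_p\pm2d\eta$. Lemma~\ref{lem:adaptive} with $\psi=1$ estimates $\mu_p$ with standard deviation $O(\rho^{p-1})$, and Lemma~\ref{lem:sketch} does so with standard deviation $O(\rho^p)$. In the respective settings these are $O(\rho^{p-2}/\sqrt K)$. We again average $C/\zeta^2$ copies.

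All biases are negligible. Medians of $O(\log d)$ repetitions allow a union bound, and all the estimates can be computed in parallel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\cC$ consist of all spectra with norm in $[0.7,0.8]$ that satisfy \eqref{eq:summary}. Lemma~\ref{lem:summary} gives (i). For (ii), let $\lambda,\lambda'\in\cC$, and mark the quantities belonging to $\lambda'$ with primes.

\textbf{Step 1: Rounding the soft counts.} Call a cell $j$ outside the core \emph{sharp} if $|m_j-m_j'|\le1/(20J^2)$. Consider a maximal run of sharp cells, with endpoints $t_a,\dots,t_b$. Along the run, $F_j-F_j'$ stays within $1/(10J)$ of $F_a-F_a'$. Choose $\xi\in[0,1)$ so that each $F_j+\xi$ is more than $1/(10J)$ from the integers. This excludes a set of measure at most $(2J+1)/(5J)<1$. Choose $\xi'\in[0,1)$ with $F_a'+\xi'\equiv F_a+\xi\pmod 1$. Put $N_j=\lfloor F_j+\xi\rfloor$ and $N_j'=\lfloor F_j'+\xi'\rfloor$. Then $N_j-N_j'$ is constant along the run. At grid points that belong to no run, put $N_j=\lfloor F_j\rfloor$ and $N'_j=\lfloor F'_j\rfloor$.

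Each $N_j$ is the floor or ceiling of $F_j$. We can therefore assign every eigenvalue in a zone to one of the two adjacent cells, and every other eigenvalue to its own cell, so that cell $j$ receives $k_j=N_j-N_{j+1}$ eigenvalues. We have $|k_j-m_j|\le2$, and $k_j=k_j'$ for sharp cells. For the other cells outside the core, $|k_j-k_j'|\le81J^2|m_j-m_j'|$ and $2\zeta\le|m_j-m_j'|/2$. So \eqref{eq:summary} gives, for every cell outside the core,
\begin{equation}\label{eq:rounded}
|k_j-k_j'|\le\frac{CJ^2\zeta\sqrt{\bar m_j+\bar m_j'}}{w(t_j)\sqrt K}.
\end{equation}

We may still choose which eigenvalues in the two zones bordering the core are assigned to the core. In each of these zones, consider the polytope of weights in $[0,1]$ that have the same moments of orders $0,\dots,P$ as the weights $\chi(\lambda_i)$. A vertex has at most $P+1$ fractional weights, and we round these to obtain the prescribed count. The $p$-th power sum of the eigenvalues assigned to the core is then within $2(P+1)(2\delta\rho)^p\le\rho^p/4$ of $\mu_p$, for $1\le p\le P$. These eigenvalues are light, and we do not move them.

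\textbf{Step 2: Moving cells to populous neighbors.} Put $\pi_i=1+m_i+m_i'$. Let the \emph{host} of $j$ be an index $i$ maximizing $\pi_i2^{-|i-j|}$, where we take $i=j$ if possible. Then $|i-j|\le\log_2(2d+1)$ and $\bar m_j+\bar m_j'\le C\pi_i$. By the triangle inequality, every host is its own host.

For each cell outside the core, move all eigenvalues assigned to it to $t_i$, where $i$ is its host. Do this in both spectra. An eigenvalue $x$ moves by $O(\delta\log d)\,w(x)$, so we obtain $\eps$-perturbations with norms in $[1/2,1]$. Let $n$ and $n'$ be the numbers of eigenvalues moved to $t_i$. By \eqref{eq:rounded},
\begin{equation}\label{eq:atom}
|n-n'|\le\frac{CJ^3\zeta\sqrt{\pi_i}}{w(t_i)\sqrt K}.
\end{equation}

\textbf{Step 3: Checking the twin conditions.} Suppose $t_i$ is heavy and $n\ne n'$. Then cell $i$ is outside the core and is its own host, so $n+n'\ge\max(1,\pi_i-5)\ge\pi_i/6$. Since $(\sqrt n-\sqrt{n'})^2\le(n-n')^2/(n+n')$, the point $t_i$ contributes at most $CJ^6\zeta^2/K$ to \eqref{eq:H}.

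Suppose $t_i$ is light. We have $\pi_i\le C/w(t_i)^2$, because both spectra have norm at most $1$. Also $w(t_i)\ge c\delta\rho$. By \eqref{eq:atom}, the point $t_i$ contributes at most $CJ^3\zeta\delta^{-2}\rho^{p-2}/\sqrt K$ to \eqref{eq:L}. The core contributes at most $2\zeta\rho^{p-2}/\sqrt K+\rho^p/2$. Summing over $i$, and using the choice of $\zeta$ and $\rho^2\sqrt K\le 1$, proves \eqref{eq:H} and \eqref{eq:L}.
\end{proof}

\section{Lower bounds for general linear measurements}

The following theorem gives the second inequality of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:lower}
In both settings, if $\lambda$ and $\lambda'$ are $K$-twins, then every tester for $(\{\lambda\},\{\lambda'\})_\eps$ makes at least $K/L$ linear measurements.
\end{thm}

Let $\Gamma$ be a standard Gaussian vector in the space of symmetric matrices, with the Frobenius inner product. For random symmetric matrices $S,S'$ independent of $\Gamma$, let $\dist_k(S,S')$ be the supremum, over deterministic algorithms making $k$ measurements, of the total variation distance between the transcripts on $S+\Gamma$ and on $S'+\Gamma$. The algorithms are adaptive or non-adaptive according to the setting. Throughout, $1\le k\le4d^2$.

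This distance satisfies the triangle inequality, and is at most its average after conditioning on common side information. It is unchanged if we add a common fixed matrix, apply a common fixed rotation, or pad both matrices with zeros. We use these facts freely.

By Gram--Schmidt, we may assume that the measurements $M_1,\dots,M_k$ are symmetric and orthonormal. The transcript $y\in\R^k$ determines them. It also determines the projection $\Pi$ onto their span, and the matrix $Y=\sum_ty_tM_t$. When $S=0$, the transcript is standard Gaussian, and we write $\E_0$ for expectation over it. A fixed $S$ has likelihood ratio
\[
\ell(S)=\exp\big(\inner YS-\|\Pi S\|_F^2/2\big).
\]
A random $S$ has likelihood ratio $\E\,\ell(S)$, where the expectation is over $S$ with $y$ held fixed.

\subsection{Changing a multiplicity}

\begin{lem}\label{lem:mult}
Let $1\le D,n\le d$ and $\beta\ne0$. Let $S_m=\beta(\sum_{i\le m}g_ig_i^T-mI)$, where the $g_i$ are independent standard Gaussian vectors in $\R^D$. Then
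\[
\dist_k(S_{n-1},S_n)^2\le CP^4k\beta^2\,(1/n+\beta^2).
\]
\end{lem}

\begin{proof}
Fix an adaptive algorithm and put $\theta=\beta^{-2}P^{-4}$. We may assume that $k/\theta\le n/2$.

\textbf{Step 1: Removing the frequently measured directions.} We grow a subspace $H$, starting from $0$. Once $M_t$ has been chosen, we repeatedly add to $H$ a unit vector $v\perp H$ with $\sum_{s\le t}\|M_sv\|^2>\theta$, until there is none. Let $R_t$ be the projection onto $H^\perp$ at that point, and let $R=R_k$. The added vectors are orthonormal and $\sum_s\|M_s\|_F^2=k$. So the final dimension $q$ of $H$ satisfies $q\le k/\theta$, and in particular $q\le n-1$. We claim that
\begin{equation}\label{eq:qv}
\sum_tR_tM_t^2R_t\preceq C\theta P^2I .
\end{equation}
To see this, set $R_0=I$ and $R_{k+1}=0$, and split a unit vector $v$ into the orthogonal pieces $v_s=(R_{s-1}-R_s)v$. Then $R_tv=\sum_{s>t}v_s$ is a sum of $O(P)$ vectors $v_{\mathcal I}=\sum_{s\in\mathcal I}v_s$, where $\mathcal I$ is a dyadic interval to the right of $t$. If $u=\min\mathcal I-1$, then $v_{\mathcal I}$ lies in the range of $R_u$, and so $\sum_{t\le u}\|M_tv_{\mathcal I}\|^2\le\theta\|v_{\mathcal I}\|^2$. Since $\sum_{\mathcal I}\|v_{\mathcal I}\|^2=O(P)$, Cauchy--Schwarz gives \eqref{eq:qv}.

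Run the algorithm on $S_n+\Gamma$. The numbers $z_t=\inner{M_t}\Gamma$ are standard Gaussian given $S_n$ and the past. Put $Z=\sum_tz_tM_t=Y-\Pi S_n$. Let $Z'=\sum_tz_t'M_t$ with fresh standard Gaussians $z_t'$, and let $N=R(Z+\ii Z')R$.

If $B_t$ are predictable symmetric matrices with $\sum_tB_t^2\preceq vI$, then $\|\sum_tz_tB_t\|$ exceeds $u$ with probability at most $2De^{-u^2/2v}$ \cite[Theorem 2.3]{Tro11}. We apply this with $B_t=R_tM_tR_t$, noting that $RZR=R(\sum_tz_tB_t)R$, and likewise for $Z'$. By \eqref{eq:qv}, the $L^{4P}$ norm of $\|N\|$ is at most $CP^{3/2}\sqrt\theta$. Hence
\begin{equation}\label{eq:N}
\big(\E(2|\beta|\,\|N\|)^{4P}\big)^{1/4P}\le\tfrac12,\qquad(\E\|N\|_F^8)^{1/8}\le C\sqrt k .
\end{equation}

\textbf{Step 2: Approximate log-convexity.} Fix a transcript $y$, and with it $H$ and $R$. Let $G$ have rows $g_1,\dots,g_m$, written in a basis adapted to $H\oplus H^\perp$. Multiply $G$ on the left by an orthogonal matrix, depending only on its first $q$ columns, that makes these columns vanish below row $q$. This shows that $G^TG$ is distributed as
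\[
[\Sigma^{1/2}\ \ \Omega]^T[\Sigma^{1/2}\ \ \Omega]+\sum_{i\le m-q}h_ih_i^T .
\]
Here $\Sigma$ is a $q\times q$ Wishart matrix with $m$ degrees of freedom, $\Omega$ is a standard Gaussian matrix, the $h_i$ are standard Gaussian in $H^\perp$, and all of these are independent. Let $f_m$ be the density of $\Sigma$. The ratio $f_{n-1}f_{n+1}/f_n^2$ depends only on the normalizing constants. Writing $\mathsf G$ for the gamma function, and using $\mathsf G(a+\frac12)\le\sqrt a\,\mathsf G(a)$,
\[
\frac{f_{n-1}f_{n+1}}{f_n^2}=\prod_{i=0}^{q-1}\frac{\mathsf G(\frac{n-i}2)^2}{\mathsf G(\frac{n-i-1}2)\,\mathsf G(\frac{n-i+1}2)}\ge\prod_{i=0}^{q-1}\frac{n-i-1}{n-i}=1-\frac qn .
\]

Let $\omega=(\Omega,h_1,\dots,h_{n-1-q})$. We can represent $S_{n-1}$, $S_n$ and $S_{n+1}$ as $B$, $B+V_1$ and $B+V_1+V_2$, where $\Sigma$ has density $f_{n-1}$, $f_n$ and $f_{n+1}$ respectively. Here $B$ is one fixed function of $(\Sigma,\omega)$, and $V_1,V_2$ are independent copies of $V=\beta(hh^T-I)$, with $h$ standard Gaussian in $H^\perp$. We have
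\[
\ell(B)\,\ell(B+V_1+V_2)=\ell(B+V_1)\,\ell(B+V_2)\,e^{-\inner{\Pi V_1}{\Pi V_2}} .
\]
Let $\E_*$ be expectation over $h$ with its law reweighted by $\ell(B+V)$. By Jensen's inequality,
\[
\ell(B)\;\E_{V_1,V_2}\ell(B+V_1+V_2)\ge\big(\E_V\ell(B+V)\big)^2\,e^{-\|\E_*V\|_F^2}.
\]
Write $\Lambda_m=\E\,\ell(S_m)$. Cauchy--Schwarz in $(\Sigma,\omega)$ now gives
\begin{equation}\label{eq:logconvex}
\sqrt{\Lambda_{n-1}\Lambda_{n+1}}\ge\Lambda_n\big(1-e(y)\big),\qquad e(y)=\frac qn+\E\big[\|\E_*V\|_F^2\mid y\big].
\end{equation}
In the last expectation, the law of $(\Sigma,\omega,h)$ for $m=n$ is reweighted by $\ell(B+V)$.

Draw $y$ as a transcript on $S_n+\Gamma$, and then draw $(\Sigma,\omega,h)$ from this reweighted law. By Bayes' rule, $(y,B+V)$ has the joint law of the transcript and $S_n$. So \eqref{eq:N} applies with $Z=Y-\Pi(B+V)$.

\textbf{Step 3: Bounding the posterior mean.} We have $\|\E_*V\|_F^2=\beta^2\|\E_*hh^T-R\|_F^2+\beta^2q$. For a fixed symmetric $M$, put $\varphi=e^{\ii\beta h^TMh}$. Gaussian integration by parts gives
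\[
\E_h[hh^T\varphi]=R\,\E_h\varphi+2\ii\beta RMR\;\E_h[hh^T\varphi].
\]
Iterate this $P$ times, and multiply by $e^{-\ii\inner M{Y-B+\beta I}}$. For $M$ in the range of $\Pi$, this turns $\varphi$ into $e^{-\ii\inner MZ}$. Now average over a standard Gaussian $M$ in that range. For every polynomial $F$, completing the square gives
\[
\E_M\big[F(\ii M)e^{-\ii\inner MZ}\big]=e^{-\|Z\|_F^2/2}\,\E_{Z'}F(Z+\ii Z').
\]
Since $e^{-\|Z\|_F^2/2}$ is proportional to $\ell(B+V)$, we obtain
\[
\E_*hh^T-R=\E_*\E_{Z'}\Big[\sum_{j=1}^{P-1}(2\beta N)^j+(2\beta N)^Phh^T\Big].
\]
We bound the $L^2$ norm of each term, over all the randomness, using $\|N^j\|_F\le\|N\|^{j-1}\|N\|_F$, H\"older's inequality and \eqref{eq:N}. The $j$-th term contributes at most $C2^{-j}|\beta|\sqrt k$. The last term has an additional factor $\|h\|^2\le\Tr(B+V)/\beta+nD$. This upper bound has the law $\chi^2_{nD}$, so its $L^8$ norm is $O(d^2)$, which is absorbed by $2^{-P}$. By Jensen's inequality, $\E\|\E_*hh^T-R\|_F^2\le C\beta^2k$. Therefore
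\[
\bar e:=\E_0[\Lambda_ne(y)]\le\frac k{\theta n}+\frac{\beta^2k}\theta+C\beta^4k\le CP^4k\beta^2(1/n+\beta^2).
\]

\textbf{Step 4: From log-convexity to total variation.} Put $\Lambda=\sqrt{\Lambda_{n-1}\Lambda_{n+1}}$. Every $\Lambda_m$ has mean $1$ under $\E_0$, so $\E_0\Lambda\le1$. By \eqref{eq:logconvex}, $\E_0(\Lambda_n-\Lambda)_+\le\bar e$. It follows that $\E_0|\Lambda_n-\Lambda|\le2\bar e$ and $\E_0\Lambda\ge1-\bar e$. By Cauchy--Schwarz, $\E_0|\Lambda-\Lambda_{n-1}|\le(2-2\E_0\Lambda)^{1/2}\le\sqrt{2\bar e}$. The lemma follows.
\end{proof}

\subsection{Changing the light eigenvalues}

We begin with small random signals. The non-adaptive half of the next lemma is the usual Hermite moment-matching argument, as in \cite{CL11}.

\begin{lem}\label{lem:small}
Let $S,S'$ be bounded random symmetric matrices with mean zero. Suppose that $(\E|\inner SM|^p)^{1/p}\le p\beta\|M\|_F$ for all $M$ and all $p\ge1$, and likewise for $S'$. Put $\alpha=P^3\beta\sqrt k$. Assume $\alpha\le P^{-2}$ in the adaptive setting, and $\alpha\beta\le P^{-2}$ in the non-adaptive setting. Then
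\begin{enumerate}
\item[(a)] $\dist_k(S,0)\le C\alpha\beta+2^{-P}$;
\item[(b)] if $\E S^{\otimes j}=\E(S')^{\otimes j}$ for all $j\le P$, then $\dist_k(S,S')\le2^{-P}$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $\Pi$ and $p\ge2$, Minkowski's inequality shows that $\|\Pi S\|_F$ has $L^p$ norm at most $p\beta\sqrt k$.

\textbf{The adaptive setting.} Let $\cG$ be the set of transcripts with all $|y_t|\le P^3$. Fix $y\in\cG$, and put $a=\inner YS$ and $b=\|\Pi S\|_F$. Both have $L^p$ norm at most $p\alpha$. Thus $\E e^{4|a|}\le2$ and $\E\,\ell(S)^2\le2$. The same holds for prefixes of $y$. By Cauchy--Schwarz in $S$, the probability on input $S+\Gamma$ that answer $t$ is the first to exceed $P^3$ in magnitude is at most
\[
\sqrt2\sup_{\|M\|_F=1}\Pr\big(|\inner M{S+\Gamma}|>P^3\big)^{1/2}\le Ce^{-cP^3}.
\]
So the transcript lies outside $\cG$ with probability at most $8^{-P}$, for each of the signals $S$, $S'$ and $0$.

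For (b), expand $\E e^{ta-t^2b^2/2}$ at $t=0$. Its Taylor polynomial of degree $P$ is the same for $S$ and $S'$. With $\xi$ standard Gaussian,
\[
\partial_t^j\,e^{ta-t^2b^2/2}=e^{ta-t^2b^2/2}\;\E_\xi(a-tb^2+\ii b\xi)^j .
\]
For $j=P+1$ and $t\in[0,1]$, the expected modulus of this is at most $2(CP^{3/2}\alpha+CP^2\alpha^2)^j\le2$. Hence $|\E\,\ell(S)-\E\,\ell(S')|\le4/(P+1)!$ on $\cG$, which proves (b).

For (a), put $\Lambda=\E\,\ell(S)$, and let $S_1,S_2$ be independent copies of $S$. Since $e^{-x}\ge1-x$,
\[
\E\,\ell(S_1+S_2)=\E\big[\ell(S_1)\ell(S_2)e^{-\inner{\Pi S_1}{\Pi S_2}}\big]\ge\Lambda^2-\|\E[\ell(S)S]\|_F^2 .
\]
As $\E S=0$, on $\cG$ we have $\|\E[\ell(S)S]\|_F\le2\beta(\E(\ell(S)-1)^2)^{1/2}\le C\alpha\beta$. The left side of the display is a likelihood ratio, so it has mean $1$ under $\E_0$. Therefore
\[
\E_0[\mathbf 1_\cG(\Lambda-1)^2]\le1+C\alpha^2\beta^2-2\E_0[\mathbf 1_\cG\Lambda]+1\le C\alpha^2\beta^2+2\cdot8^{-P},
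\]
which proves (a).

\textbf{The non-adaptive setting.} Now $\Pi$ is fixed. Let $\nu$ and $\nu'$ be the laws of $\Pi S$ and $\Pi S'$, restricted to the ball of radius $\alpha$. By Markov's inequality, the restriction discards mass at most $e^{-cP^3}$. Since $\beta\sqrt k\le d$, Cauchy--Schwarz shows that it changes each moment tensor of order at most $P$ by at most $e^{-cP^3}$. Let $\nu_j,\nu_j'$ be the $j$-th moment tensors of $\nu,\nu'$. Then
\[
\E_0\Big(\int\ell\,d(\nu-\nu')\Big)^2=\iint e^{\inner V{V'}}\,d(\nu-\nu')(V)\,d(\nu-\nu')(V')=\sum_{j\ge0}\frac{\|\nu_j-\nu_j'\|_F^2}{j!}.
\]
Moreover $\|\nu_j\|_F^2=\iint\inner V{V'}^j\,d\nu\,d\nu\le(j\beta\alpha)^j\le j!\,(e\alpha\beta)^j$, and likewise for $\nu'$. In (b) the terms with $j\le P$ are negligible. In (a), where $S'=0$, so are the terms with $j\le1$. Summing the remaining geometric series proves both claims.
\end{proof}

We next construct a short list of numbers whose moments can be adjusted at will. Let $T_s$ be the Chebyshev polynomial with $T_s(\cos\theta)=\cos s\theta$.

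\begin{lem}\label{lem:buffer}
If $b\in\R^P$ and $\|b\|_1\le1/4$, then there are $u_1,\dots,u_{P+1}\in[-1,1]$ with $\sum_jT_s(u_j)=b_s$ for $1\le s\le P$.
\end{lem}

\begin{proof}
Let $q(z)$ be the degree-$P$ Taylor polynomial of $\exp(-\sum_s2b_sz^s/s)$. The coefficients of $q-1$ have $\ell_1$ norm at most $e^{1/2}-1<1$, so $q$ has no zeros in the closed unit disc. Put $F(z)=q(z)+z^{2P+2}q(1/z)$. The function $z^{2P+2}q(1/z)/q(z)$ has modulus $1$ on the unit circle and vanishes at $0$, so it has modulus less than $1$ inside. Thus $F$ has no zeros inside the circle. It has none outside, since $F(z)=z^{2P+2}F(1/z)$. Also $F(\pm1)\ne0$. Its zeros are therefore $e^{\pm\ii\theta_j}$ for $1\le j\le P+1$. Since $F$ and $q$ agree up to order $P$ at $0$, comparing their logarithms gives $\sum_j\cos s\theta_j=b_s$. Take $u_j=\cos\theta_j$.
\end{proof}

For the rest of this section, $\sigma=\eps/d$, $D=\lfloor d/(20JP)\rfloor$, and $U$ is a Haar orthogonal matrix. For a random matrix $A$ we write $[A]=\sigma^{-1}UAU^T$, with $U$ independent of $A$.

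\begin{prop}\label{prop:light}
Let $x,y$ be lists in $[-2\rho,2\rho]$ with equal lengths and equal sums, each containing some value at least $D$ times. Suppose that $|\sum_ix_i^p-\sum_iy_i^p|\le\tau(2\rho)^p$ for $p\le P$, where $1\le\tau\le d^2$. Let $z$ be any list that completes them to $d$ entries. Then for $k\le K/L$,
\[
\dist_k\big([\diag(x,z)],[\diag(y,z)]\big)\le L\tau\rho^2\sqrt k+1/d .
\]
\end{prop}

\begin{proof}
Put $\rho'=2P^6\rho$. A \emph{move} replaces at most $P+2$ entries by new entries with the same sum. The old and new entries must lie in $[-\rho',\rho']$. The move must also leave untouched at least $D/3$ copies of some value $x_*\in[-2\rho,2\rho]$. It is \emph{exact} if it preserves the first $P$ power sums.

\textbf{Step 1: The cost of a move.} Let $E$ be the span of the eigenvectors belonging to the changed entries $a_j$ and to the copies of $x_*$. Condition on $E$ and on all other eigenvectors. After subtracting its conditional mean, which the move does not change, the rotated and scaled matrix is
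\[
S=\sigma^{-1}\sum_j(a_j-x_*)\big(u_ju_j^T-I_E/\dim E\big),
\]
where $(u_j)$ is a Haar orthonormal frame in $E$. For a uniform unit vector $u\in\R^m$ and traceless $M$, the $L^p$ norm of $u^TMu$ is at most $Cp\|M\|_F/m$. This follows from the Gaussian case \cite{Ver18} by writing $g=\|g\|u$ and applying Jensen's inequality. So Lemma~\ref{lem:small} applies with $\beta=CP\rho'/(\sigma D)\le L\rho$. Its hypothesis on $\alpha$ holds because $k\le K/L$, and $\rho^2K=1$ or $\rho^4K=1$ in the respective settings.

By part (a), any move changes the matrix by at most $L\rho^2\sqrt k+2\cdot2^{-P}$ in $\dist_k$. By exchangeability, $\E S^{\otimes i}$ is a symmetric polynomial of degree $i$ in the $a_j$, and so is determined by their first $i$ power sums. By part (b), an exact move therefore costs at most $2^{-P}$. It remains to pass from $x$ to $y$ with at most $d$ exact moves and $O(\tau)$ other moves.

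\textbf{Step 2: Ordering the entries.} Set aside $P+1$ entries of each list. Pair the rest arbitrarily as $(x_i,y_i)$ for $i\le n$, and define
\[
v_i=\big(T_s(x_i/\rho')-T_s(y_i/\rho')\big)_{1\le s\le P},\qquad v=\sum_iv_i .
\]
Since $|T_s'|\le s^2$, we have $\|v_i\|_1\le2P^{-3}$. The coefficient of $u^p$ in $T_s(u)$ has magnitude at most $s^p/p!$, so
\[
\|v\|_1\le P(\tau+2P+2)\big(e^{P^{-5}}-1\big)\le C\tau P^{-3}.
\]
The first coordinate of $v$ is $O(P^{-5})$, because the full lists have equal sums.

The Steinitz lemma \cite{GS80} states that vectors of norm at most $1$ in an $m$-dimensional normed space, with sum zero, can be ordered so that every partial sum has norm at most $m$. Append to $P^3v_i$ two coordinates, indicating whether $x_i$ and $y_i$ equal the repeated values of their lists. Subtract the average of these vectors, and apply the lemma in the $\ell_1$ norm. We obtain an order in which, for every $t$,
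\begin{equation}\label{eq:steinitz}
\Big\|\sum_{i\le t}v_i-\frac tn\,v\Big\|_1\le CP^{-2}.
\end{equation}
In addition, either $(x_i)_{i>t}$ or $(y_i)_{i<t}$ contains at least $D/2-O(P)\ge D/3$ copies of its repeated value.

\textbf{Step 3: The moves.} For a \emph{state} $b\in\R^P$, let the \emph{buffer} be the list $\rho'u_1,\dots,\rho'u_{P+1}$ given by Lemma~\ref{lem:buffer}. First replace the entries set aside from $x$ by the buffer that has the same sum and state $(b_1,0,\dots,0)$. Here $b_1=O(P^{-5})$. Then, for $i=1,\dots,n$, replace $x_i$ by $y_i$ and simultaneously $b$ by $b+v_i$. These moves are exact.

Divide them into $\lceil\tau\rceil$ consecutive groups of size at most $n/\tau+1$. After each group, make one more move that resets $b_2,\dots,b_P$ to zero. By \eqref{eq:steinitz}, at all times
\[
\|b\|_1\le CP^{-2}+\|v\|_1(1/\tau+1/n)\le CP^{-2},
\]
so the buffer exists. A final move replaces the buffer by the entries set aside from $y$, which have the same sum.
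\end{proof}

\subsection{Twins are indistinguishable}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Normalize as in Definition~\ref{def:twins}, and let $1\le k\le K/L$ for a sufficiently large $L$. In particular $K\ge L$. We construct hard distributions on $O(\eps)$-perturbations, which suffices after rescaling $\eps$.

\textbf{Step 1: Preparing the spectra.} Round every heavy eigenvalue to the nearest grid point, and continue to call it heavy. From now on $n_x,n_x'$ are the multiplicities of the at most $2J+1$ heavy values. Merging atoms does not increase Hellinger distance, so \eqref{eq:H} still holds with right side $2/K$. There are at most $C\min(d,\rho^{-2})$ heavy eigenvalues. Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:l1}
\sum_xw(x)|n_x-n_x'|\le\frac{C\min(\sqrt d,1/\rho)}{\sqrt K}.
\end{equation}

Next we arrange that $\lambda$ contains at least $3D$ copies of some $x_*$ with $|x_*|\le3/\sqrt d$. At least $3d/4$ of the original eigenvalues have magnitude at most $2/\sqrt d$. If $\rho<4/\sqrt d$, they have all been rounded, and the pigeonhole principle supplies $x_*$. Otherwise they are light, and some cell contains at least $3d/(8J)$ of them. By Carath\'eodory's theorem, their counting measure has the same moments of orders $0,\dots,P$ as a measure supported on $P+1$ of these points. Replace them by this measure, with its weights rounded to integers having the same total. This creates $x_*$, and changes the $p$-th power sum by at most $(P+1)\rho^p$ for $p\le P$. In this second case we do the same to $\lambda'$.

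\textbf{Step 2: Matching the heavy eigenvalues.} In this step $x$ ranges over the heavy values other than $x_*$. Put $\nu=\eps^2D/d$, and let
\[
b_x=\lfloor(1-\nu)\min(n_x,n_x')\rfloor,\qquad a_x=n_x-b_x,\qquad a_x'=n_x'-b_x .
\]
By \eqref{eq:l1}, both $\sum a_x$ and $\sum a_x'$ are at most $\nu d+2J+1+Cd/\sqrt K\le2\eps^2D$. Since $a_x\ge\nu n_x$ and $a_x'\ge\nu n_x'$, we have
\[
|\sqrt{a_x}-\sqrt{a_x'}|\le\nu^{-1/2}|\sqrt{n_x}-\sqrt{n_x'}| .
\]
Remove from $\lambda$ exactly $a_x$ copies of each $x$, and $D-\sum a_x$ copies of $x_*$. Let $B$ be the diagonal matrix formed by the remaining $d-D$ entries. With independent standard Gaussian vectors $g_{x,i}\in\R^D$, define
\begin{align*}
A_0&=B\oplus\Big(x_*I+\sum_x\frac{x-x_*}D\sum_{i\le a_x}g_{x,i}g_{x,i}^T\Big),\\
A_1&=B\oplus\Big((x_*-s)I+\sum_x\frac{x-x_*}D\sum_{i\le a_x'}g_{x,i}g_{x,i}^T\Big),\qquad s=\sum_x\frac{(x-x_*)(a_x'-a_x)}D .
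\end{align*}
By \eqref{eq:l1}, $|s|\le L/\sqrt{dK}\le\eps/\sqrt d$.

With probability $1-2e^{-c\eps^2D}$, the matrix with columns $g_{x,i}/\sqrt D$ has all singular values in $1\pm O(\eps)$ \cite{Ver18}. Congruence by such a matrix multiplies each eigenvalue by $1\pm O(\eps)$, by Ostrowski's theorem \cite[Theorem 4.5.9]{HJ13}. So the second block of $A_0$ has $a_x$ eigenvalues equal to $x\pm O(\eps)w(x)$ for each $x$, and its other eigenvalues are exactly $x_*$. Thus the spectrum of $A_0$ is an $O(\eps)$-perturbation of $\lambda$. The same description holds for $A_1$, with $a_x'$ and $x_*-s$.

We pass from $[A_0]$ to $[A_1]$ by adding or deleting one vector $g_{x,i}$ at a time, together with its share of the shift $s$. Condition on $U$ and on the vectors belonging to other values. Each step is then an instance of Lemma~\ref{lem:mult} with $\beta=(x-x_*)/(\sigma D)$. Here $|\beta|\le Lw(x)$, and $nw(x)^2\le C$ for $n\le\max(n_x,n_x')$. So the step between $n-1$ and $n$ vectors costs at most $Lw(x)\sqrt{k/n}$. Summing over the steps, and using Cauchy--Schwarz and \eqref{eq:H},
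\[
\dist_k([A_0],[A_1])\le L\sqrt k\sum_xw(x)\,|\sqrt{a_x}-\sqrt{a_x'}|\le L\sqrt{k/K}.
\]
If $\rho<4/\sqrt d$, all multiplicities other than that of $x_*$ now match those of $\lambda'$, and hence that one matches too. In this case put $A_2=A_1$ and skip the next step.

\textbf{Step 3: Matching the light eigenvalues.} Let $\mathbf z$ list the eigenvalues of $A_1$ that correspond to heavy values, and let $\mathbf x$ list the others. Let $\mathbf y$ list the light eigenvalues of $\lambda'$. The lists $\mathbf x$ and $\mathbf y$ are deterministic and have the same length, which is at least $3d/4$. Each contains some value at least $D$ times.

Put $\tau_0=1/(\rho^2\sqrt K)\ge1$. By \eqref{eq:l1}, $\mathbf x$ is obtained from the light part of $\lambda$ by adding or deleting at most $C\tau_0$ copies of $x_*$, and shifting at most $D$ copies by $-s$, where $D|s|\le C\tau_0\rho$. Together with \eqref{eq:L} and Step 1, this shows that the $p$-th power sums of $\mathbf x$ and $\mathbf y$ differ by at most $CP\tau_0(2\rho)^p$ for $p\le P$.

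Shift all entries of $\mathbf y$ by the same amount, so that the sums of the two lists agree. The shift is at most $CP\tau_0\rho/d\le CP/\sqrt{dK}\le\eps/\sqrt d$. The hypotheses of Proposition~\ref{prop:light} then hold with $\tau=CP^2\tau_0$. Put $A_2=\diag(\mathbf y,\mathbf z)$. Conditioning on $\mathbf z$, we get
\[
\dist_k([A_1],[A_2])\le L\tau_0\rho^2\sqrt k+1/d=L\sqrt{k/K}+1/d .
\]

\textbf{Step 4: The hard distributions.} With probability $1-e^{-cd}$ we have $\|\sigma\Gamma\|\le C\eps/\sqrt d$. By Weyl's inequality, the spectra of $UA_0U^T+\sigma\Gamma$ and $UA_2U^T+\sigma\Gamma$ are $O(\eps)$-perturbations of the original $\lambda$ and $\lambda'$ respectively, each with probability at least $0.99$. For $k\le K/L$, the transcripts of any $k$ measurements on these two inputs are within total variation distance $0.01$. Averaging over the coins of a tester shows that it cannot be correct with probability $2/3$ on both.
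\end{proof}

\begin{rmk}\label{rmk:necessary}
The two query models do differ at high precision. Let $\cP$ distinguish $|\Tr A|\le10\|A\|_F/\sqrt d$ from $\Tr A\ge30\|A\|_F/\sqrt d$, and let $\eps=1/d$. Measuring the trace and estimating $\|A\|_F$ shows that $\Ql(\cP_\eps)=O(1)$. A tester for $\cP$ must distinguish $\Gamma$ from $\Gamma+sI$ with $s=100/\sqrt d$. For $k$ vector-matrix-vector queries, the measurements are supported on a subspace of dimension at most $2k$, so $\|\Pi I\|_F^2\le2k$. The Kullback--Leibler divergence between the transcripts is then at most $s^2k$. Hence $\Qv(\cP)=\Omega(d)=\Omega(1/\eps)$.
\end{rmk}

\section{Applications}\label{sec:apps}

In this section $\eps$ is a small constant, and every bound holds in both query models. We first show how positive eigenvalues can hide negative ones. A related construction for Schatten norms appears in \cite{Yan26}.

\begin{lem}\label{lem:gadget}
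For every integer $m\ge1$ there are lists $X,X'$ of equal length at most $3m$ with the following properties. Exactly $m$ entries of $X$ equal $-1$, and all other entries of both lists are at least $1$. Each list satisfies $\sum|x|^p\le C_pm$ for $p\ge1$, where $C_p$ depends only on $p$. Their $p$-th power sums differ by at most $(CP^5)^p$ for $1\le p\le P$.
\end{lem}

\begin{proof}
Let $N=P+1$, and let $x_j=2j^4-1$ for $0\le j\le N$. The divided difference on these nodes annihilates polynomials of degree at most $P$. Its weights are proportional to $(-1)^j\omega_j$, where $\omega_0=1$. Factoring $j^4-i^4=(j^2-i^2)(j^2+i^2)$ gives, for $j\ge1$,
\[
\omega_j=\frac{4\,(N!)^2}{(N-j)!\,(N+j)!}\prod_{i=1}^N\Big(1+\frac{j^2}{i^2}\Big)^{-1}\le4\cdot2^{-j}.
\]
Put $\lfloor m\omega_j\rfloor$ copies of $x_j$ in $X$ for even $j$, and in $X'$ for odd $j$. Pad the shorter list with ones, of which at most $N+1$ are needed. The $p$-th power sums then differ by at most $2(N+1)(2N^4)^p$. The other claims follow from the bound on $\omega_j$.
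\end{proof}

Suppose that two spectra have norms in $[1/2,1]$, and consist of $aX$ and $aX'$ together with common entries. They are then twins at the resolution $\rho=CP^5a+4/\sqrt d$, provided that this is at most $1$. Indeed, their heavy parts agree, and their light power sums differ by at most $\rho^p$ for $p\le P$.

\begin{corollary}\label{cor:count}
Let $\gamma\ge d^{-1/2}$, and let $r\ge0$ and $\Delta\ge1$ be integers with $(r+\Delta)\gamma^2\le c$. Consider deciding whether $A$ has at most $r$ eigenvalues below $-\gamma\|A\|_F$, or at least $r+\Delta$ eigenvalues below $-2\gamma\|A\|_F$. This takes $\tT(\gamma^{-2}(1+r/\Delta^2))$ adaptive queries, and $\tT(\gamma^{-4})$ non-adaptive queries.
\end{corollary}

\begin{proof}
For the upper bounds, let $\lambda,\lambda'$ be $K$-twins from the two sides of $\cP_\eps$. If $\rho>\gamma/100$, then $K=O(\gamma^{-2})$ or $K=O(\gamma^{-4})$ in the respective settings. Suppose that $\rho\le\gamma/100$. By \eqref{eq:H} and \eqref{eq:L}, the squared norms of $\lambda$ and $\lambda'$ differ by at most $6/\sqrt K$. So $\lambda$ has at most $r$ entries below $-1.5\gamma\|\lambda\|_2$, and $\lambda'$ has at least $r+\Delta$. These entries are heavy, and \eqref{eq:H} gives $\gamma^2(\sqrt{r+\Delta}-\sqrt r)^2\le C/K$. Hence $K\le C\gamma^{-2}(1+r/\Delta^2)\le C\gamma^{-4}$.

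For the lower bounds, start with one entry $0.7$, $r$ copies of $-3\gamma$, and zeros. Replace some zeros by $3\gamma X'$ or by $3\gamma X$, with $m=\Delta$. This gives twins with $\rho=\widetilde O(\gamma)$, which yields the terms $\gamma^{-2}$ and $\gamma^{-4}$. (If that resolution exceeds $1$, these bounds are trivial.) Alternatively, replace $\Delta$ zeros by $-3\gamma$ in one spectrum only. This gives adaptive $K$-twins with $K=c\gamma^{-2}r/\Delta^2$, whenever this value is at least $\gamma^{-2}$. In both constructions, all $\eps$-perturbations are valid instances on the correct side. So Theorem~\ref{thm:lower} applies.
\end{proof}

The case $r=0$ and $\Delta=1$ is the tolerant version of the Frobenius norm PSD test of \cite{NSW22}. We turn to their question about $\ell_p$ distance. Let $A_-$ be the negative part of $A$, and let $\|\cdot\|_p$ be the Schatten-$p$ norm.

\begin{corollary}\label{cor:psd}
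Fix $1\le p<\infty$, and a constant $\gamma>0$ that is sufficiently small in terms of $p$. Distinguishing PSD matrices from matrices with $\|A_-\|_p\ge\gamma\|A\|_p$ takes $\tT(d)$ adaptive queries, and $\tT(d^2)$ non-adaptive queries.
\end{corollary}

\begin{proof}
Take $m=\lfloor d/3\rfloor$ in Lemma~\ref{lem:gadget}, and pad both lists with ones to length $d$. Their squared norms are $\Theta(d)$ and differ by $\widetilde O(1)$. After scaling by some $a=\Theta(d^{-1/2})$, they are twins with $\rho=\widetilde O(d^{-1/2})$. Every $\eps$-perturbation of the second is positive. Every $\eps$-perturbation of the first has $m$ entries below $-a/2$, and $\ell_p$ norm $O_p(ad^{1/p})$. Theorem~\ref{thm:lower} gives the lower bounds.

The non-adaptive upper bound is trivial. For the adaptive one, note that $\|A_-\|_p\ge\gamma\|A\|_p$ implies $\lambda_{\min}(A)\le-\gamma'\|A\|_p$ with $\gamma'=\gamma d^{-1/p}$. By \cite[Corollary 3]{NSW22}, such matrices can be distinguished from PSD matrices with $\widetilde O(d^{1-1/p}/\gamma')=\widetilde O(d)$ vector-matrix-vector queries.
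\end{proof}

\section{Conclusion and Open Problems}

For stable spectral problems, one explicit quantity governs both query models, and one tester attains it. Several questions remain.

\begin{itemize}
\item Can the term $\|A\|_F/\sqrt d$ be removed from Definition~\ref{def:problem}? Because of this term, Theorem~\ref{thm:main} does not cover all tolerant testing problems in Schatten-$p$ distance for $p<2$.
\item We did not optimize the factor $L$. What is the right power of $1/\eps$, and can $\log d$ be replaced by $\log\kappa$? In particular, the dependence on $\gamma$ in Corollary~\ref{cor:psd} is open.
\item Our adaptive tester uses about $\sqrt\kappa$ rounds. Is there an analogue of Definition~\ref{def:twins} for a prescribed number of rounds, or for one-sided error?
\end{itemize}

\end{document}
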